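# Strong solutions of rank-based equations beyond triple collisions: a phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ichiba, Karatzas and Shkolnikov proved that a system of competing Brownian particles has a unique strong solution up to its first triple collision. They conjectured that strong solutions fail to exist after that time. We show that the answer depends on the Varadhan–Williams exponents α of the triples of consecutive diffusion coefficients. Triple collisions occur exactly when some α is positive. If every α is below an absolute positive constant, pathwise uniqueness and strong existence hold for all time, so the conjecture is false in general. If some α exceeds 2/3, no strong solution exists. Both results hold for any number of particles and arbitrary drifts.

## 1. Introduction

For $x\in\mathbb R^N$, let $x_{(1)}\le\dots\le x_{(N)}$ be the ordered coordinates, and let $r_i(x)$ be the rank of $x_i$, with ties resolved lexicographically. Given $g_k\in\mathbb R$ and $\sigma_k>0$, competing Brownian particles solve

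$$dX_i=g_{r_i(X)}\,dt+\sigma_{r_i(X)}\,dW_i,\qquad i=1,\dots,N,\qquad X(0)=x, \tag{1}$$

where $W$ is a standard Brownian motion in $\mathbb R^N$. The basic question is whether $W$ determines $X$.

### Previous results

Weak existence and uniqueness in law follow from Bass and Pardoux [2]. Fernholz, Ichiba, Karatzas and Prokaj [4] proved pathwise uniqueness for $N=2$. Ichiba, Karatzas and Shkolnikov [10] extended this to all $N$, up to the first triple collision. They conjectured that "strong solutions fail to exist beyond the time of the first triple collision" [10, Remark 1].

Following [8, 10], Sarantsev [13] proved that triple collisions at positive times are almost surely absent if and only if $(\sigma_k^2)$ is concave. This settles strong solvability in the concave case. Ichiba and Karatzas [9, Theorem 3.1] obtain loss of strength after a triple collision for the degenerate coefficients $(1,0,1)$. To my knowledge, the question was not decided, in either direction, for any nondegenerate system with triple collisions. See [5] for a recent account.

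### Results

For a positive triple $(\sigma_1,\sigma_2,\sigma_3)$, put $\omega=(\sigma_1^2\sigma_2^2+\sigma_2^2\sigma_3^2+\sigma_3^2\sigma_1^2)^{1/2}$ and

$$\xi=\arctan\frac{\omega}{\sigma_2^2},\quad \theta_1=\arctan\frac{\sigma_1^2-\sigma_2^2}{2\omega},\quad \theta_2=\arctan\frac{\sigma_3^2-\sigma_2^2}{2\omega},\quad \alpha=\frac{\theta_1+\theta_2}{\xi}.$$

This is the exponent of Varadhan and Williams [15] for the two gaps. It is scale invariant and has the sign of $\sigma_1^2-2\sigma_2^2+\sigma_3^2$. Also $\alpha<1$, since $\sin(\xi-\theta_1-\theta_2)$ is a positive multiple of $\omega^2+\sigma_2^4$. For general $N$, set

$$\alpha_k=\alpha(\sigma_{k-1},\sigma_k,\sigma_{k+1}),\qquad 2\le k\le N-1.$$

Sarantsev's condition is $\max_k\alpha_k\le0$.

**Theorem A.** *There is an absolute constant $\alpha_*>0$ with the following property. Let $N\ge3$ and $\max_k\alpha_k<\alpha_*$. Then, for every $g$ and every $x$ with no four coordinates equal, (1) has a pathwise unique strong solution on $[0,\infty)$.*

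**Theorem B.** *Let $N\ge3$ and $\alpha_k>2/3$ for some $k$. Let $(X,W)$ solve (1), with any $g$ and $x$, and let*

$$\tau_k=\inf\{t\ge0:X_{(k-1)}(t)=X_{(k+1)}(t)\}.$$

*If $\tau$ is a stopping time such that $\tau$ and $X(\cdot\wedge\tau)$ are measurable functions of $W$, then $\tau\le\tau_k$ almost surely. Moreover, (1) has no strong solution on any interval $[0,t]$ with $t>0$, and pathwise uniqueness fails.*

Thus, for every $N\ge3$, the conjecture fails on a nonempty open set of coefficients with triple collisions, while on another open set there is no strong solution. For example, $\sigma=(s,1,\dots,1)$ has triple collisions with positive probability for every $s>1$. Its solution is strong for $s$ close to $1$. It is not strong for $s=5$, where $\alpha_2\approx0.72$.

Since $\alpha$ is continuous and vanishes on constant triples, Theorem A has the following consequence.

**Corollary.** *There is an absolute $\varepsilon_0>0$ such that the conclusion of Theorem A holds whenever $|\sigma_{k+1}/\sigma_k-1|\le\varepsilon_0$ for all $k$. In particular, it holds for all large $N$ if $\sigma_k=s(k/N)$, where $s:[0,1]\to(0,\infty)$ is any continuous function.*

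We do not compute $\alpha_*$, and we do not locate the boundary between the two phases.

### Method

Both proofs study the difference $D$ of two three-particle solutions, modulo translations. The system makes about $\varepsilon^{-\alpha}$ visits to the triple point at spatial scale $\varepsilon$. Each visit can create a difference of size $\varepsilon$.

For Theorem B, an algebraic identity shows that $|D|^\gamma$ is a submartingale for $\gamma\ge2/3$ when there is no drift. We compare its growth with the visits to the triple point. This comparison is inspired by Tsirelson's argument for Walsh Brownian motion [14]; see also [7].

For Theorem A, we show that a difference of size $\varepsilon$ becomes macroscopic with probability $O(\varepsilon^\beta)$, where $\beta>0$ stays bounded below as $\alpha\downarrow0$.

## 2. Preliminaries

Write $\bar x$ for the orthogonal projection of $x$ onto $\Pi=\{\sum_i x_i=0\}$. A *cluster* is a maximal set of equal coordinates. We use the following standard facts.

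**(F1)** By [2], the joint law of $(X,W)$ is unique, and every solution is strong Markov in its filtration. Girsanov's theorem removes the drift on bounded time intervals. The driftless law is invariant under Brownian scaling. The map $x\mapsto-x$ reverses the order of the $\sigma_k$.

**(F2)** Suppose a real Itô process $Y$ has drift bounded by $\mu$, and $0<c_0\le d\langle Y\rangle/dt\le C_0$. Tanaka's formula and the occupation formula give

$$E\int_0^t1_{\{|Y|\le\varepsilon\}}\,ds\le C(c_0,C_0)\,\varepsilon(\sqrt t+\mu t).$$

In particular, ties occupy zero time.

**(F3)** The ranked particles satisfy [11, Lemma 1]

$$dX_{(k)}=g_k\,dt+\sigma_k\,dB_k+\tfrac12(dL_{k-1}-dL_k).$$

Here the $B_k$ are independent Brownian motions, $L_0=L_N=0$, and $L_k$ is continuous, nondecreasing, and carried by $\{X_{(k)}=X_{(k+1)}\}$.

**(F4)** While a group of particles with consecutive ranks does not meet the others, it solves the smaller system with that block of coefficients. This stopped solution can be continued to a global one. Consequently, if two solutions with the same $W$ agree at a stopping time $T$, and pathwise uniqueness holds for the block of each cluster of $X_T$, then they agree for some time after $T$. By [4], this applies to clusters of size at most two.

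**(F5)** With positive probability, a solution stays in any prescribed tube around a continuous path starting at $x$, on a bounded time interval (the support theorem, [1, §I.8]).

### Three particles

For $N=3$, the ties form six half-lines $\ell_m$, $m\in\mathbb Z/6\mathbb Z$, which divide the plane $\Pi$ into six *chambers*. Number them cyclically, with the lower two particles tied on the even half-lines.

Put $a_j=(\sigma_j^2+\sigma_{j+1}^2)^{1/2}$. Define $R\asymp|\bar x|$ and $\vartheta\in[0,\xi]$ by

$$\zeta=Re^{\mathrm i\vartheta}=\omega^{-1}\big[a_1(x_{(3)}-x_{(2)})+a_2e^{\mathrm i\xi}(x_{(2)}-x_{(1)})\big].$$

Define the angle $\Theta\in\mathbb R/6\mathbb Z$ to equal $m$ on $\ell_m$ and to interpolate linearly in $\vartheta$ on each chamber. Put

$$U=\log R+\vartheta\tan\theta_1-\frac{\tan\theta_1+\tan\theta_2}{2\xi}\,\vartheta^2,\qquad h=R^\alpha\cos(\alpha\vartheta-\theta_1).$$

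The function $h$ comes from [15].

**Lemma 1.** *Let $N=3$ and $g=0$.*

*(a) While $\bar X\ne0$, the lift of $\Theta$ is a local martingale with $d\langle\Theta\rangle=(\xi R)^{-2}dt$. Its Tanaka local time on the even half-lines is $dL_1/(\xi a_1R)$.*

*(b) While $\bar X\ne0$, the finite variation part of $U$ is $-(\tan\theta_1+\tan\theta_2)(2\xi R^2)^{-1}dt$.*

*(c) If $\alpha>0$, then $h\asymp|\bar x|^\alpha$. The process $h(X)$ is a local martingale while $\bar X\neq0$, and a submartingale on $[0,\infty)$.*

*Proof.* We have $a_1a_2\cos\xi=\sigma_2^2$ and $a_1a_2\sin\xi=\omega$. By (F3), the martingale part of $\zeta(X)$ is a standard planar Brownian motion. Itô's formula for $\log\zeta$ gives, with independent Brownian motions $\beta_1,\beta_2$,

$$d\log R=\frac{d\beta_1}R-\tan\theta_1\frac{dL_1}{a_1R}-\tan\theta_2\frac{dL_2}{a_2R},\qquad d\vartheta=\frac{d\beta_2}R+\frac{dL_1}{a_1R}-\frac{dL_2}{a_2R}.$$

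The local time terms cancel in both $U$ and $h$. This gives (b) and, since $h$ is harmonic in $\zeta$, the local martingale property in (c). The cosine in $h$ is bounded below because its argument lies between $-\theta_1$ and $\theta_2$. For $\eta>0$ the process $(h(X)-\eta)^+$ is therefore a submartingale, and letting $\eta\downarrow0$ completes (c).

Near an even half-line, let $Y$ be the signed difference of the two close particles. Then $\operatorname{Im}\zeta=|Y|/a_1$, so

$$\pm\xi(\Theta-m)=\arg(\operatorname{Re}\zeta+\mathrm iY/a_1).$$

The process in parentheses is a planar Brownian motion plus a real finite variation term carried by $\{Y=0\}$. That term does not change the argument. Odd half-lines are symmetric. The local time is read off from $|\Theta-m|=\vartheta/\xi$. ∎

**Lemma 2.** *Let $\alpha_k>0$. Call a time* pure *if the ranks $k-1,k,k+1$ then form a cluster of size exactly three. For each $t>0$, with positive probability $(0,t)$ contains a pure time. Almost surely on $\{\tau_k<\infty\}$, pure times accumulate at $\tau_k$ from the right.*

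*Proof.* We may take $g=0$. By (F5), with positive probability the three particles are within $\eta$ of one another at time $t/2$, and at distance at least $1$ from the rest. By Lemma 1(c), their autonomous projected system hits $0$ before radius $\sqrt\eta$ with probability $1-O(\eta^{\alpha/2})$. Its expected exit time from that disc is $O(\eta)$. For small $\eta$ this proves the first claim.

After $\tau_k$, the cluster containing the three ranks evolves for a while as an autonomous system started from a total tie. For that system, the probability of a pure time in $(0,t)$ is positive and, by scaling, independent of $t$. Blumenthal's zero–one law proves the second claim. ∎

## 3. Proof of Theorem B

The constant $2/3$ comes from the following identity.

**Lemma 3.** *Let $b\in\mathbb R^3$ satisfy $b_1+b_2+b_3=0$, and let $P$ be the projection onto $\Pi$. The eigenvalues of $\Gamma=P\operatorname{diag}(b_i^2)P$ on $\Pi$ are $|b|^2/2$ and $|b|^2/6$. Consequently, for $0<\alpha<1$ and $\Psi(z)=(|z|^2+\varepsilon^2)^{\alpha/2}$,*

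$$\tfrac12\operatorname{tr}(\Gamma\nabla^2\Psi)\ge\tfrac\alpha4\big(\alpha-\tfrac23\big)(|z|^2+\varepsilon^2)^{\alpha/2-1}|b|^2 .$$

*Proof.* The trace is $\frac23|b|^2$. The determinant on $\Pi$ is

$$\tfrac13\sum_{i<j}b_i^2b_j^2=\tfrac13\Big(\sum_{i<j}b_ib_j\Big)^2=\tfrac1{12}|b|^4.$$

This gives the eigenvalues. The left side of the inequality is at least $\frac\alpha2(|z|^2+\varepsilon^2)^{\alpha/2-1}\big[\operatorname{tr}\Gamma-(2-\alpha)\|\Gamma\|\big]$, which equals the right side. ∎

In the spirit of Gyöngy and Krylov [6], we test strength with the Euler scheme. Put $[t]=\varepsilon^2\lfloor t/\varepsilon^2\rfloor$ and

$$dX^\varepsilon_i=g_{r_i(X^\varepsilon_{[t]})}\,dt+\sigma_{r_i(X^\varepsilon_{[t]})}\,dW_i,\qquad X^\varepsilon_0=x.$$

**Proposition 4.** *Let $\alpha=\alpha_k>2/3$, and let $\tau$ be a bounded stopping time with $P(\tau>\tau_k)>0$. Then $\sup_{t\le\tau}|X_t-X^\varepsilon_t|$ does not tend to $0$ in probability as $\varepsilon\downarrow0$.*

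*Proof.* Suppose that it does. Pass to an equivalent measure under which $X$ is driftless on a sufficiently long bounded interval. Then $X^\varepsilon_i$ has a bounded drift, which vanishes when $r_i(X_t)=r_i(X^\varepsilon_{[t]})$.

By Lemma 2, there are a stopping time $T$, a number $d\in(0,1)$ and an $\mathcal F_T$-event of positive probability with the following properties. On this event $T<\tau$, and at time $T$ three fixed particles, say $1,2,3$, coincide, have ranks $k-1,k,k+1$, and are at distance at least $2d$ from the others. Condition on this event. Decrease $\tau$, keeping $\tau>T$, so that the distance to the others stays at least $d$ on $[T,\tau]$.

Put $e_t=|X^\varepsilon_t-X^\varepsilon_{[t]}|/\varepsilon$, so that $Ee_t\le C$. Let $\tau_\varepsilon$ be the minimum of $\tau$ and the first $t\ge T$ with $|X_t-X_t^\varepsilon|+\varepsilon e_t\ge d/2$. Then $P(\tau_\varepsilon=\tau)\to1$.

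Let $Z$ and $Z^\varepsilon$ be the planar projections of the first three coordinates of $X$ and $X^\varepsilon$, and let $D=Z-Z^\varepsilon$. On $[T,\tau_\varepsilon)$ both equations use permutations of the same three coefficients. Hence

$$dD=P\operatorname{diag}(b_t)\,d(W_1,W_2,W_3)+O(I_t)\,dt,\qquad \textstyle\sum_i b_{t,i}=0,$$

where $I_t$ indicates that the rankings of $Z_t$ and $Z^\varepsilon_{[t]}$ differ. By bounded convergence, with $\sup\emptyset=0$,

$$m_\varepsilon:=E\sup_{T\le t<\tau_\varepsilon}(|D_t|+\varepsilon)^\alpha\to0 .$$

**Step 1.** We show that $EG_\varepsilon\to0$, where

$$G_\varepsilon=\int_T^{\tau_\varepsilon}(|D_t|+\varepsilon)^{\alpha-2}|b_t|^2\,dt.$$

Itô's formula and Lemma 3 give

$$c\,EG_\varepsilon\le m_\varepsilon+C\,E\int_T^{\tau_\varepsilon}(|D_t|+\varepsilon)^{\alpha-1}I_t\,dt. \tag{2}$$

Let $\Delta_t$ be the distance from $Z_t$ to the six half-lines. If $I_t=1$, then $\Delta_t\le|D_t|+\varepsilon e_t$. Together with (F2), this shows $E\int_T^{\tau_\varepsilon}I_t\,dt\to0$. It also bounds the integrand in (2) by $\Delta_t^{\alpha-1}(1+e_t)^{1-\alpha}I_t$.

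Since $3(1-\alpha)<1$, (F2) gives $E\int_T^\tau\Delta_t^{3(\alpha-1)}dt<\infty$. Hölder's inequality with exponents $3,3,3$ completes the step.

**Step 2.** We show that each visit of $Z$ to $0$ contributes to $G_\varepsilon$. For a small $\gamma\in(0,1)$, define

$$T_1=T,\qquad s_n=|D_{T_n}|\vee\varepsilon,\qquad S_n=T_n+2\gamma s_n^2,\qquad T_{n+1}=\inf\{t\ge S_n:Z_t=0\}.$$

Let $J_n$ be the second half of $[T_n,S_n]$. Work conditionally on $\mathcal F_{T_n}$, on the event $\{T_n<\tau_\varepsilon\}$.

The three-particle system, continued autonomously after $\tau$, spends time at least $|J_n|/10$ in each chamber during $J_n$ with some probability $p$. By (F5) we have $p>0$, and by scaling $p$ does not depend on $\gamma$ or $s_n$. Choose $\gamma$ so that, with probability at least $1-p/2$, both $X$ and $X^\varepsilon$ move by less than $s_n/10$ on $[T_n,S_n]$.

Suppose both events occur and $S_n\le\tau_\varepsilon$. Then the Euler scheme uses at most two rankings of the three particles on $J_n$:

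- If $|J_n|\le\varepsilon^2$, the interior of $J_n$ contains at most one grid point.
- Otherwise $s_n=|D_{T_n}|=|Z^\varepsilon_{T_n}|$, and $[t]\ge T_n$ for $t\in J_n$. A disc of radius $s_n/10$ centred at a point of norm $s_n$ meets at most two closed chambers.

A nonconstant triple has at least three distinct permutations. So in some chamber the coefficient vector of $X$ differs from both vectors used by $X^\varepsilon$. Also $|D|+\varepsilon\le3s_n$ on $J_n$. Therefore $J_n$ contributes at least $cs_n^\alpha$ to $G_\varepsilon$.

At most one $n$ satisfies $T_n<\tau_\varepsilon<S_n$. Summing over $n$,

$$\frac p2\,E\sum_ns_n^\alpha1_{\{T_n<\tau_\varepsilon\}}\le C\,EG_\varepsilon+m_\varepsilon\to0. \tag{3}$$

**Step 3.** By Lemma 1(c), $h(Z)$ is a martingale on each interval $[S_n\wedge\tau_\varepsilon,T_{n+1}\wedge\tau_\varepsilon]$. Its conditional expected increment on $[T_n,S_n\wedge\tau_\varepsilon]$ is at most $Cs_n^\alpha$. So (3) gives $Eh(Z_{\tau_\varepsilon})\to0$, and hence $Z_\tau=0$ almost surely.

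The same argument applies to $\tau\wedge(T+q)$ for every rational $q>0$. Thus $Z$ vanishes on $[T,\tau]$, contradicting (F2). ∎

*Proof of Theorem B.* We may assume that $\tau$ is bounded. Write $\tau=f(W)$ and $X(\cdot\wedge\tau)=F(W)$. The laws of $(X,X^\varepsilon,W,\tau)$ are tight. Let $(X,X^0,W,\tau)$ denote a subsequential limit.

The pair $(X^0,W)$ solves (1). Indeed, (F2) applies uniformly to $X_i^\varepsilon-X_j^\varepsilon$. We may therefore replace the coefficients by continuous ones that agree with them outside a small neighbourhood of the ties, pass to the limit, and then shrink the neighbourhood.

By (F1), $(X^0,W)$ has the law of $(X,W)$. Hence $X^0(\cdot\wedge\tau)=F(W)=X(\cdot\wedge\tau)$. It follows that $\sup_{t\le\tau}|X_t-X^\varepsilon_t|\to0$ in probability, and Proposition 4 gives $\tau\le\tau_k$.

By Lemma 2, $P(\tau_k<t)>0$ for every $t>0$, so there is no strong solution on $[0,t]$. Pathwise uniqueness fails by the Yamada–Watanabe theorem. ∎

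## 4. Pathwise uniqueness for three particles

### 4.1 Reduction

For $\kappa\in(0,1)$, let $\mathcal P_\kappa$ consist of the triples with

$$\kappa\le\sigma_1,\sigma_2\le1,\qquad 0<\sigma_3\le1,\qquad \delta:=|\sigma_1-\sigma_2|>0,\qquad |\sigma_2-\sigma_3|\le\delta/\kappa.$$

After scaling and possibly reversal, every nonconstant triple lies in some $\mathcal P_\kappa$.

Moreover, all triples with $0<\alpha\le1/4$ can be placed in a single class $\mathcal P_{\kappa_0}$. To see this, normalize $\sigma_3\le\sigma_1=1$. Then $\alpha>0$ gives $\sigma_2<1$ and $|\sigma_2^2-\sigma_3^2|\le1-\sigma_2^2$, so $|\sigma_2-\sigma_3|\le2\delta/\sigma_2$. If $\sigma_2\to0$, then $\liminf\tan\theta_1\ge1/2$ and $\liminf\theta_2\ge0$, so $\liminf\alpha\ge\frac2\pi\arctan\frac12>\frac14$. Hence $\sigma_2$ is bounded below.

Throughout this section, **the constants $c,C>0$ depend only on $\kappa$**. In particular, they do not depend on $\delta$. On $\mathcal P_\kappa$ we have $c|\bar x|\le R\le C|\bar x|$, $\xi\ge c$, $|\tan\theta_j|\le C$, and

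$$\frac{\sigma_1^2-2\sigma_2^2+\sigma_3^2}{2\omega}=\tan\theta_1+\tan\theta_2\le C\alpha^+. \tag{4}$$

**Proposition 5.** *For each $\kappa$ there is $\hat\alpha(\kappa)>0$ such that pathwise uniqueness holds for $N=3$, all $g$ and all $x$, whenever $\sigma\in\mathcal P_\kappa$ and $\alpha<\hat\alpha(\kappa)$.*

Constant triples are covered by Veretennikov's theorem for additive noise and bounded measurable drift [16]. So Proposition 5 gives pathwise uniqueness for every triple with $\alpha<\min(1/4,\hat\alpha(\kappa_0))$.

Let $X,X'$ be two solutions with the same $W$ and $x$. It suffices to prove that they agree on $[0,1]$. Put $D=\bar X-\bar X'$. For $\{i,j,k\}=\{1,2,3\}$ with $i<j$, set

$$Y_k=X_i-X_j,\qquad Y_k'=X_i'-X_j',\qquad u_k=Y_k-Y_k'=D_i-D_j.$$

Say that pair $k$ is *inverted* if $Y_kY_k'<0$, that is, if $0<Y_k/u_k<1$. Let $I_t$ now indicate that some pair is inverted. For almost every $t$, the rankings of $X$ and $X'$ agree when $I_t=0$.

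Change measure so that $X$ is driftless on a bounded interval long enough for the arguments below. The drift of $X'$ is then bounded in norm by $BI_t$, where $B\ge1$ depends on $g$ and $\sigma$. With $0/0=0$, define

$$A_t=\int_0^t\frac{I_s}{|D_s|}\,ds.$$

The next lemma uses Le Gall's interpolation argument [12].

**Lemma 6.** *(a) Under any locally equivalent measure for which both drifts are bounded by $\mu$, we have $EA_t\le C(\sqrt t+\mu t)$.*

*(b) On an interval where no pair other than $k$ is inverted, $u_k$ accumulates no local time at zero.*

*Proof.* For $s\in[0,1]$, put $Y^s=sY_k+(1-s)Y_k'$. Its quadratic variation rate lies in $[\kappa^2/2,2]$, because any two of the $\sigma_j$ sum to at least $\kappa$. When pair $k$ is inverted,

$$\lim_{\varepsilon\downarrow0}\frac1{2\varepsilon}\int_0^11_{\{|Y^s|\le\varepsilon\}}\,ds=\frac1{|u_k|}.$$

By Fatou's lemma and (F2),

$$E\int_0^t\frac{1_{\{Y_kY'_k<0\}}}{|u_k|}\,dr\le C(\sqrt t+\mu t).$$

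Since $|u_k|\le\sqrt2|D|$, this proves (a).

On an interval as in (b), $d\langle u_k\rangle\le C1_{\{Y_kY_k'<0\}}dt$, so $\int d\langle u_k\rangle/|u_k|<\infty$. By the occupation formula, both one-sided local times at zero have zero increment. ∎

### 4.2 Six functions of the difference

Let $k(m)$ be the pair tied on $\ell_m$. Three consecutive half-lines correspond to three different pairs. For $D\ne0$, put

$$w_k=(D_i+D_j-2D_k)+\mathrm i u_k,\qquad \varphi_k=|\arg w_k|\in[0,\pi].$$

Then $|w_k|\asymp|D|$. With $k=k(m)$, define

$$\Phi_m(D)=\log|w_k|+\frac{\varphi_k(\pi-\varphi_k)}{250}+1_{\{m\text{ odd}\}}\Big(\frac9{10}\sin\varphi_k-\frac{\log2}2+\frac1{50}\Big).$$

This is a smooth function of $(\operatorname{Re}w_k,|u_k|)$. Where $u_k\ne0$, its Laplacian in $w_k$ satisfies

$$\Delta_{w_k}\Phi_m\le-\frac1{125|w_k|^2}. \tag{5}$$

**Lemma 7.** *We have $\Phi_{m-1}+\Phi_{m+1}-2\Phi_m\le-1/50$ if $m$ is odd, and also if $m$ is even and $u_{k(m)}=0$.*

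*Proof.* The second term of $\Phi_m$ lies in $[0,1/100]$. Put $k=k(m)$ and $y=\sin\varphi_k\in[0,1]$. Direct expansion gives

$$\frac{|w_i|^2|w_j|^2}{|w_k|^4}=\frac{1+4y^2+20y^4}4 .$$

Also,

$$1+4y^2+20y^4\le1+3.6y+6.48y^2+7.77y^3+6.99y^4\le e^{3.6y}.$$

For odd $m$, the second difference is therefore at most

$$(1.8y-\log2+0.02)-2\big(0.9y-\tfrac12\log2+0.02\big)=-0.02.$$

If $u_k=0$, then $|w_i|=|w_j|=|w_k|/\sqrt2$ and $\sin\varphi_i=\sin\varphi_j=1/\sqrt2$. For even $m$, the second difference is then at most $2(-\log2+0.9/\sqrt2+0.03)<-0.05$. ∎

### 4.3 A Lyapunov function for nearby solutions

Put

$$\Lambda=\frac{\delta^2R}{|D|},$$

and consider the region $\mathcal G=\{D\ne0,\ \Lambda\ge M\}$, where $M$ is large. There $|D|/R\le1/M$.

If $I=1$ in $\mathcal G$, then $\bar X$ is within $|D|$ of exactly one half-line $\ell_m$. Let $I^m$ indicate this situation. In it, $|\Theta-m|\le C/M$, and only pair $k=k(m)$ is inverted. The martingale part of $X-X'$ then has components $\pm\delta_m\,dW_i$, $\mp\delta_m\,dW_j$ and $0$, where

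$$\delta_m=\delta\quad(m\text{ even}),\qquad \delta_m=|\sigma_2-\sigma_3|\quad(m\text{ odd}).$$

So the martingale part of $w_k$ is a planar Brownian motion run at speed $2\delta_m^2$. Define

$$dH=\Big(\frac1{R^2}+\sum_m\frac{\delta_m^2I^m}{|D|^2}\Big)dt .$$

**Lemma 8.** *There are $M=M(\kappa)$ and a function $V(\bar X,D)$ such that, in $\mathcal G$, we have $\big|V-\log|D|\big|\le C$ and*

$$dV\le d\mathcal M-c\,dH+CB\,dA,\qquad d\langle\mathcal M\rangle\le C\,dH,$$

*where $\mathcal M$ is the local martingale part of $V$.*

*Proof.* We interpolate the $\Phi_m$ in the angle $\Theta$, and then cancel the remaining positive local time terms. The interpolation uses four ingredients.

- $\widetilde\Phi_m$ is a smooth function on $\Pi\setminus\{0\}$ with $|\widetilde\Phi_m-\Phi_m|\le\eta$, such that $\widetilde\Phi_m-\log|D|$ is homogeneous of degree zero.
- $\lambda_m(\Theta)=(1-|\Theta-m|)^+$.
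- $\chi$ is a fixed smooth function, supported in $(-1/2,1/2)$ and equal to $1$ on $[-1/4,1/4]$.
- $f$ is continuous, $2$-periodic and smooth on $[0,2]$, with $f(0)=0$. It satisfies $f''\le-1/1000$ on $[0,2]$, $f''\le-F$ near $1$, and $\int_0^2|f''|\le1/200$. Thus $f'$ jumps by at most $1/200$ at even integers.

We choose $\eta\le1/800$ to be a small absolute constant, then $F$ large, and finally $M$ large. Set

$$V_0=\sum_m\lambda_m(\Theta)\widetilde\Phi_m(D)+\sum_m\chi(\Theta-m)(\Phi_m-\widetilde\Phi_m)(D)+f(\Theta).$$

**Step 1: local time terms of $V_0$.** On the support of $\chi(\Theta-m)$, only pair $k(m)$ can be inverted. By Lemma 6(b), the kink of $\Phi_m$ at $u_{k(m)}=0$ contributes nothing.

The local time of $\Theta$ at $m$ has coefficient

$$\tfrac12\big[\widetilde\Phi_{m-1}+\widetilde\Phi_{m+1}-2\widetilde\Phi_m+f'(m+)-f'(m-)\big].$$

This coefficient is bounded. By Lemma 7 it is nonpositive for odd $m$. By Lemma 7 and continuity, it is also nonpositive for even $m$ when $|u_{k(m)}|\le2\eta_1|D|$, for an absolute $\eta_1>0$. By Lemma 1(a), the total local time contribution is at most

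$$C_1\sum_{m\text{ even}}1_{\{\bar X\in\ell_m,\ |u_{k(m)}|>2\eta_1|D|\}}\frac{dL_1}{|\bar X|}. \tag{6}$$

**Step 2: $dt$ terms of $V_0$.** When $I=0$, the process $D$ does not move. By Lemma 1(a), the drift is

$$\frac1{2\xi^2R^2}\Big[f''(\Theta)+\sum_m\chi''(\Theta-m)(\Phi_m-\widetilde\Phi_m)\Big]\le-\frac c{R^2},$$

once $\eta$ is small.

When $I^m=1$, we have locally

$$V_0=\Phi_m(D)+|\Theta-m|(\widetilde\Phi_{m\pm1}-\widetilde\Phi_m)(D)+f(\Theta).$$

By (5), the drift is at most

$$-c\frac{\delta_m^2}{|D|^2}+\frac CM\frac{\delta_m^2}{|D|^2}+\frac{C\delta_m}{R|D|}+\frac{f''(\Theta)}{2\xi^2R^2}+\frac{CB}{|D|},$$

with constants independent of $F$. The third term bounds the covariation of $\Theta$ and $D$.

For even $m$, this term is at most $C\delta^2/(M|D|^2)$. For odd $m$, it is at most $\frac c2\delta_m^2|D|^{-2}+CR^{-2}$. The $f''$ term absorbs $CR^{-2}$ if $F$ is large and $M$ is so large that $f''(\Theta)\le-F$. Hence the $dt$ terms of $V_0$ are at most

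$$-c\,dH+CB\,dA. \tag{7}$$

**Step 3: cancelling (6).** Fix a smooth function $J$ with $J(y)=|y-1/2|$ outside $(1/4,3/4)$. For $u\ne0$, put

$$G(y,u)=|u|J(y/u)-|y|.$$

Then $|G|\le C|u|$. For $0<y/u<1$, the gradient of $G$ is $O(1)$ and its Hessian is $O(1/|u|)$. For $y/u\notin(0,1)$, we have $G=\pm|u|/2$.

For even $m$, choose a smooth function $q_m(\bar X,D)\ge0$ equal to $C_1/|\bar X|$ times fixed angular cutoffs in $\bar X$ and $D$, such that:

- $q_m=C_1/|\bar X|$ on the $m$th set in (6);
- $q_m=0$ unless $|u_{k(m)}|\ge\eta_1|D|$ and $\bar X$ is within angle $\pi/6$ of $\ell_m$.

Define

$$V=V_0+\sum_{m\text{ even}}q_m\,G(Y_{k(m)},u_{k(m)}).$$

Each new term is $O(|D|/R)$. It is a smooth function minus $q_m|Y_{k(m)}|$, so its local time term is $-q_m\,dL_1$. These terms cancel (6).

When $I=0$, only $\bar X$ moves and $G$ is locally constant in $y$. The additional drift is then at most $C|D|/R^3\le C/(MR^2)$.

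When $I=1$ on the support of $q_m$, we have $I^m=1$. The gradient of $q_mG$ is then $O(1/R)$, and its Hessian is $O(1/(R|D|))$. The additional drift is at most

$$\frac C{R|D|}+\frac{CB}R\le\frac CM\frac{\delta^2}{|D|^2}+\frac{CB}{|D|}.$$

For large $M$, both errors are absorbed in (7).

Finally, the gradients of $V$ in $\bar X$ and in $D$ are $O(1/R)$ and $O(1/|D|)$ respectively. This gives $d\langle\mathcal M\rangle\le C\,dH$. ∎

### 4.4 Reaching the region $\mathcal G$

**Lemma 9.** *For each $M'$ there are $t_1,K_1,p>0$, depending only on $\kappa$ and $M'$, with the following property. Let $T\le1$ be a stopping time with $0<|D_T|\le\delta^2/B$, and let $T'=T+t_1|D_T|^2/\delta^4$. With conditional probability at least $p$,*

$$\sup_{[T,T']}|D|\le K_1|D_T|\qquad\text{and}\qquad\delta^2R_{T'}\ge M'|D_{T'}|.$$

*Proof.* Shift time and apply Brownian scaling, so that $T=0$, $|D_0|=\delta^2\le1$ and $T'=t_1$. The drift of $X'$ is now bounded by $I_t$. Label the particles so that $X_1\le X_2\le X_3$ initially. Then $X_j'-X_i'\ge-2$ initially, for $i<j$.

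Put $\nu=4/\kappa$. Let $Q$ be the measure under which $W$ has drift $v=(-\nu^2,-\nu,\nu)$ on $[0,t_1]$. Let $Z$ be either $X$ or $X'$. Under $Q$:

- $Z_3-Z_1$ and $Z_3-Z_2$ have drift at least $\nu\kappa-2=2$;
- $Z_2-Z_1$ always has drift at least $-\nu-2$, and has drift at least $\nu^2\kappa-\nu-2\ge2$ when particle 3 is on top.

The martingale parts of these six differences have quadratic variation rate at most $2$. By the exponential inequality, they all stay above $-4-t$ with $Q$-probability at least $1-6e^{-4}>3/4$.

On that event, $Z_3-Z_j\ge t-6$ for $j=1,2$. Also $Z_2-Z_1\ge t-t_0$ for $t\ge6$, where $t_0=6\nu+30$. So after $t_0$ both solutions have the same ranking, $D$ is constant, and $R_t\ge c(t-t_0)$.

It remains to control $D$ on $[0,t_0]$. Its diffusion coefficient is $O(\delta I)$, and its $Q$-drift is $O(I)$. Since

$$\frac{\delta^2}{|D|^2+\delta^4}\le\frac1{2|D|},$$

both the drift and the quadratic variation of $\log(|D|^2+\delta^4)$ are bounded by $C\,dA$. Lemma 6(a) and Doob's inequality give

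$$E^Q\sup_{t\le t_0}\log\frac{|D_t|^2+\delta^4}{2\delta^4}\le C.$$

Thus $\sup_{t\le t_0}|D_t|\le K_1\delta^2$ with $Q$-probability at least $3/4$, for some $K_1=K_1(\kappa)$.

Choose $t_1$ with $c(t_1-t_0)\ge M'K_1$. The required event has $Q$-probability at least $1/2$. By Cauchy–Schwarz, its original probability is at least $\frac14e^{-|v|^2t_1}$. ∎

### 4.5 Proof of Proposition 5

Let $\tau=1\wedge\inf\{t:BA_t\ge1\}$.

**Lemma 10.** *There are $\alpha_0>0$ and $\beta\in(0,1]$, depending only on $\kappa$, such that the following holds when $\alpha\le\alpha_0$. For every stopping time $T$ and every $0<d\le\delta^2/B$,*

$$P\big(\text{after }T,\ |D|\text{ reaches }d\text{ before it vanishes and before }\tau\ \big|\ \mathcal F_T\big)\le C\,(|D_T|/d)^\beta.$$

*Proof.* Take $\alpha_0$ small. By Lemma 8, Lemma 1(b) and (4), both processes

$$V-CBA\qquad\text{and}\qquad V-U-CBA$$

have, in $\mathcal G$, finite variation part at most $-c\,dH$ and quadratic variation at most $C\,dH$. For a small $\gamma=\gamma(\kappa)>0$, the exponentials of $\gamma$ times these processes are therefore positive local supermartingales in $\mathcal G$. Before $\tau$ they are comparable to $|D|^\gamma$ and $(|D|/R)^\gamma$ respectively.

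Start from a state with $D\neq0$ and $\Lambda\ge KM$. Consider the event that, before $D$ vanishes and before $\tau$, either $\Lambda$ falls to $M$ or $|D|$ grows by the factor $K$. By optional stopping it has probability at most $CK^{-\gamma}$. Fix $K$ so that this is at most $1/2$.

Apply Lemma 9 with $M'=KM$, and put $K_0=2KK_1$. From any state with $0<|D|\le\delta^2/B$, the probability that $|D|$ grows by the factor $K_0$, before it vanishes and before $\tau$, is at most $1-p/2$. Iterating at successive hitting times proves the lemma, with

$$\beta=\min\Big(1,\ \frac{-\log(1-p/2)}{\log K_0}\Big).\qquad∎$$

Set $\hat\alpha(\kappa)=\min(\alpha_0,\beta)$, and assume $\alpha<\hat\alpha(\kappa)$. By (F4) and translation invariance, if $D$ vanishes at a stopping time, it stays zero until $\bar X$ next hits $0$.

Let $T_1$ be the first time at which $\bar X=\bar X'=0$. Let $T_{n+1}$ be the first such time at or after $T_n+\varepsilon^2$. Put $n_\varepsilon=\#\{n:T_n\le1\}$.

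If $\alpha\le0$, then $n_\varepsilon\le1$ by [13]. If $\alpha>0$, then Lemma 1(c) and scaling give, for $\varepsilon\le1$,

$$Eh(X(2))\ge\sum_nE\big[h(X_{T_n+\varepsilon^2})-h(X_{T_n});\,T_n\le1\big]=c'\varepsilon^\alpha En_\varepsilon,$$

with $c'>0$. In either case, $En_\varepsilon=O(\varepsilon^{-\alpha^+})$.

Fix $0<d\le\delta^2/B$, and suppose that $|D|$ exceeds $d$ before $\tau$. Then, for some $n$ with $T_n\le1$, one of two things happens:

- $|D|$ reaches $d$ during $[T_n,T_n+\varepsilon^2]$;
- $|D|$ reaches $d$ after $T_n+\varepsilon^2$, before vanishing and before $\tau$.

Since $D_{T_n}=0$ and the coefficients are bounded,

$$E\Big[\sup_{[T_n,T_n+\varepsilon^2]}|D|^\beta\ \Big|\ \mathcal F_{T_n}\Big]=O(\varepsilon^\beta).$$

Markov's inequality and Lemma 10 now give

$$P\Big(\sup_{t\le\tau}|D_t|>d\Big)=O(\varepsilon^{\beta-\alpha^+})\longrightarrow0 .$$

So $D=0$ on $[0,\tau]$. Then $A_\tau=0$, and hence $\tau=1$. The two solutions have the same rankings on $[0,1]$, so by (1) they coincide there. ∎

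## 5. Proof of Theorem A

It remains to exclude collisions of four or more particles, uniformly in $N$.

**Lemma 11.** *There is an absolute $\alpha^\circ>0$ with the following property. For a driftless system of $n\ge4$ particles with $\max_k\alpha_k<\alpha^\circ$ and $\bar x\ne0$, the process $\bar X$ almost surely never hits $0$.*

*Proof.* Put $v_k=\sigma_k^2$, normalized so that $\max_k v_k=1$. By (4) for $\mathcal P_{\kappa_0}$, the second differences of $v$ are at most $C\alpha^\circ$. By compactness, any string of at most six consecutive terms is uniformly close to a nonnegative concave sequence when $\alpha^\circ$ is small.

Write $\mathcal L=\sum_kv_k\partial_k^2$. It suffices to find a smooth function $\Psi=\log|\bar x|^2+O(1)$ on $\{x_1\le\dots\le x_n,\ \bar x\ne0\}$ such that

$$\mathcal L\Psi\ge0,\qquad(\partial_{k+1}-\partial_k)\Psi\ge0\ \text{ on }\{x_k=x_{k+1}\}. \tag{8}$$

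Indeed, by (F3), $\Psi$ of the ranked process is then a continuous local submartingale, and so it cannot tend to $-\infty$.

For $n\ge5$, take $\Psi=\log|\bar x|^2$. The boundary derivatives vanish. With $y=\bar x/|\bar x|$, the remaining condition is

$$(1-1/n)\sum_kv_k\ge2\sum_kv_ky_k^2. \tag{9}$$

**The case $n\ge6$.** A nonnegative concave sequence of six terms with maximum $1$ has sum at least $5/2$. Apply this to a string containing the maximum of $v$. Since $\frac56\cdot\frac52>2$, (9) holds for small $\alpha^\circ$, uniformly in $n$.

**The case $n=5$.** Every nonnegative concave $v$ is a nonnegative combination of $(0,1,2,3,4)$, its reverse, and the unit vectors $e_2,e_3,e_4$. For $(0,1,2,3,4)$, the left side of (9) is $8$, and the right side is smaller because $y\neq\pm e_5$. The reverse is symmetric.

If $2\le k\le4$ and $y_k\le0$, then $2|y_k|\le|y_1+y_2|\le\sqrt{6/5}$. The case $y_k\ge0$ is symmetric. So $2y_k^2\le3/5<4/5$, and (9) is strict for $e_k$ too. By compactness, (9) holds for small $\alpha^\circ$.

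**The case $n=4$.** Put

$$a=x_4-x_1,\qquad b=x_3-x_2,\qquad z=x_1+x_4-x_2-x_3,\qquad r^2=a^2+b^2.$$

Then $b\ge0$ and $|z|\le a-b$. Let

$$\Psi_\epsilon=\log r^2+\epsilon\Big(\frac{z^2}{r^2}+\frac{a^2b^2}{2r^4}\Big).$$

On the middle face $b=0$, the boundary derivative in (8) is $2\partial_b\Psi_\epsilon=0$. On the outer faces $z=\pm(a-b)$, it is

$$(\partial_a-\partial_b\mp2\partial_z)\Psi_\epsilon=(2+O(\epsilon))\frac{a-b}{r^2}.$$

So the boundary conditions hold for all small $\epsilon\ge0$.

If $v_1+v_4\le v_2+v_3$, then

$$\mathcal L\Psi_0=2(v_2+v_3-v_1-v_4)\frac{a^2-b^2}{r^4}\ge0.$$

This case is due to Bruggeman and Sarantsev [3, Theorem 1.3].

Otherwise the two second differences of $v$ have positive sum, so both are $O(\alpha^\circ)$ in absolute value. After rescaling, $v$ is close to $\frac12(1-3s,\,1-s,\,1+s,\,1+3s)$ for some $|s|\le1/3$. For this linear sequence,

$$\mathcal L=\partial_a^2+\partial_b^2+2\partial_z^2+6s\,\partial_a\partial_z-2s\,\partial_b\partial_z .$$

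We have $\mathcal L\log r^2=0$, and

$$\mathcal L\frac{z^2}{r^2}=\frac4{r^4}\big[a^2+b^2+z^2-2sz(3a-b)\big]\ge\frac4{r^4}\big[(a-|z|)^2+b^2\big]\ge\frac{8b^2}{r^4},$$

$$\mathcal L\frac{a^2b^2}{2r^4}=\frac1{r^2}-\frac{8a^2b^2}{r^6}\ge\frac1{r^2}-\frac{8b^2}{r^4}.$$

Thus $\mathcal L\Psi_\epsilon\ge\epsilon/r^2$. Fix a small $\epsilon>0$. The second derivatives of $\Psi_\epsilon$ are $O(r^{-2})$, so (8) persists for all $v$ close enough to a linear sequence. ∎

*Proof of Theorem A.* Take

$$\alpha_*=\min\big(1/4,\ \hat\alpha(\kappa_0),\ \alpha^\circ\big).$$

Suppose a solution has a cluster of at least four particles at some time. The first such time is positive. From a slightly earlier rational time, the particles of that cluster evolve as an autonomous block. They are not all tied at the rational time, and they then collide totally. By Lemma 11, (F1) and a countable union, this event has probability zero.

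Now let $X,X'$ be two solutions with the same $W$ and $x$, and let $T=\inf\{t:X_t\ne X'_t\}$. On $\{T<\infty\}$, all clusters of $X_T=X'_T$ have size at most three. By Proposition 5 and the remark following it, together with (F4), the solutions agree for some time after $T$. This contradicts the definition of $T$, so $T=\infty$ almost surely.

Pathwise uniqueness follows. Together with weak existence, the Yamada–Watanabe theorem gives strong existence. ∎

## References

1. R. F. Bass, *Diffusions and Elliptic Operators*, Springer, 1998.
2. R. F. Bass and É. Pardoux, Uniqueness for diffusions with piecewise constant coefficients, *Probab. Theory Related Fields* 76 (1987).
3. C. Bruggeman and A. Sarantsev, Multiple collisions in systems of competing Brownian particles, *Bernoulli* 24 (2018); arXiv:1309.2621.
4. E. R. Fernholz, T. Ichiba, I. Karatzas and V. Prokaj, Planar diffusions with rank-based characteristics and perturbed Tanaka equations, *Probab. Theory Related Fields* 156 (2013).
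5. H. Guérin and N. Krell, Well-posedness of state-dependent rank-based interacting systems, arXiv:2601.06383 (2026).
6. I. Gyöngy and N. Krylov, Existence of strong solutions for Itô's stochastic equations via approximations, *Probab. Theory Related Fields* 105 (1996).
7. H. Hajri and O. Raimond, Stochastic flows and an interface SDE on metric graphs, arXiv:1310.3576.
8. T. Ichiba and I. Karatzas, On collisions of Brownian particles, *Ann. Appl. Probab.* 20 (2010).
9. T. Ichiba and I. Karatzas, Degenerate competing three-particle systems, *Bernoulli* 28 (2022); arXiv:2006.04970.
10. T. Ichiba, I. Karatzas and M. Shkolnikov, Strong solutions of stochastic equations with rank-based coefficients, *Probab. Theory Related Fields* 156 (2013); arXiv:1109.3823.
11. T. Ichiba, V. Papathanakos, A. Banner, I. Karatzas and R. Fernholz, Hybrid Atlas models, *Ann. Appl. Probab.* 21 (2011).
12. J.-F. Le Gall, Applications du temps local aux équations différentielles stochastiques unidimensionnelles, *Séminaire de Probabilités XVII*, Springer, 1983.
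13. A. Sarantsev, Triple and simultaneous collisions of competing Brownian particles, *Electron. J. Probab.* 20 (2015); arXiv:1401.6255.
14. B. Tsirelson, Triple points: from non-Brownian filtrations to harmonic measures, *Geom. Funct. Anal.* 7 (1997).
15. S. R. S. Varadhan and R. J. Williams, Brownian motion in a wedge with oblique reflection, *Comm. Pure Appl. Math.* 38 (1985).
16. A. Yu. Veretennikov, On strong solutions and explicit formulas for solutions of stochastic integral equations, *Math. USSR-Sb.* 39 (1981).
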